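\documentclass[12pt]{article}
\usepackage{latexsym,amssymb,amsmath}
\def\cO{{\cal O}}\def\cA{{\cal A}}\def\cF{{\cal F}}\def\cK{{\cal K}}
\def\cR{{\cal R}}\def\cT{{\cal T}}\def\cY{{\cal Y}}
\def\CC{{\mathbb C}}\def\PP{{\mathbb P}}\def\BB{{\bf B}}
\def\g{{\mathfrak g}}\def\mm{{\mathfrak m}}\def\bb{{\mathfrak b}}
\def\ot{\otimes}\def\otc{\otimes\cdots\otimes}
\def\Wedge{{\textstyle\bigwedge}}
\def\proof{\medskip\noindent{\em Proof.}\enspace}
\def\qed{\nobreak\quad\nobreak$\Box$\medbreak}
\def\mg{\medskip\noindent}\def\bg{\bigskip\noindent}

\begin{document}
\title{The optimal determinant twist in the vanishing theorems of
Demailly and Manivel}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The Kodaira-Akizuki-Nakano theorem \cite{an} fails for ample vector
bundles $E$ of rank $e>1$ on a projective $n$-fold. P.A. Griffiths
\cite{gr} discovered that in bidegree $(n,q)$, a twist by $\det E$
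restores it for symmetric powers. J-P. Demailly \cite{de1} treated all
tensor powers and all bidegrees $(p,q)$, at the price of a twist by
$(\det E)^{e-1+n-p}$. L. Manivel \cite[Theorem A]{ma} then obtained the
exponent $l+n-p$ for a product of $l$ symmetric powers and any number
of exterior powers.

Demailly suggested that the term $n-p$ could be replaced by
$\min(n-p,n-q)$, and that this could be optimal (\cite{de2}, see the
introduction of \cite{ma}). For one symmetric and one exterior power,
F. Laytimi and W. Nahm \cite{ln1} found a vanishing range which is
symmetric in $p$ and $q$, but depends on the degree of the symmetric
power.

In this paper we determine the function that should replace $n-p$. Near
the diagonal $p=q$ it is only half of the suggested one. Put
$\rho(0,0)=0$, and otherwise
$$\rho(a,b)=\min\Big(a,\;b,\;\Big\lfloor\frac{a+b-1}{4}\Big\rfloor\Big).$$
Throughout, $a=n-p$ and $b=n-q$, where $0\le p,q\le n$.

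\bg {\bf Theorem A.} {\em On a smooth complex projective $n$-fold $X$,
consider a nef vector bundle $E$ of rank $e$ and an ample line bundle
$L$. Let $d_1,\ldots,d_l\ge 0$ and $1\le j_1,\ldots,j_m\le e$. Then
$$H^{p,q}(X,S^{d_1}E\otc S^{d_l}E\ot\Wedge^{j_1}E\otc\Wedge^{j_m}E
\ot(\det E)^k\ot L)=0$$
for $p+q>n+\sum_i(e-j_i)$, under any one of the following conditions:
\begin{itemize}
\item[(i)] $k\ge l+\min(a,b)$,
\item[(ii)] $k\ge e-1+\rho(a,b)$,
\item[(iii)] $k\ge l+\max(\rho(a,b),25e^3)$.
\end{itemize}}

By (i) and (iii), Manivel's exponent $l+a$ can be lowered to
$l+\rho(a,b)$ whenever $a+b>100e^3$. In each rank this leaves out only
finitely many pairs $(a,b)$, and for $l\ge e-1$ no pair is left out,
by (ii). The theorem also holds for $E$ ample and $L$ nef, if the total
degree in $E$ is positive: on a finite cover, $E$ is then the product of
a nef bundle and an ample line bundle.

Part (i) is the exponent suggested by Demailly. It comes from a
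rearrangement of Manivel's induction, and we claim no novelty for it;
Demailly's problem is also the subject of \cite{ln2}, which we have not
been able to consult. Our results are (ii), (iii) and their optimality.

A Schur power $S_\lambda E$ is a summand of a product of $l(\lambda)$
symmetric powers, where $l(\lambda)$ is the length of $\lambda$. We thus
have the following special case.

\bg {\bf Theorem A'.} {\em With $E$ and $L$ as above, and for every
partition $\lambda$,
$$H^{p,q}(X,S_\lambda E\ot(\det E)^{e-1+\rho(a,b)}\ot L)=0
\quad for\; p+q>n.$$
If $a+b>100e^3$, one can replace $e-1$ by $l(\lambda)$.}

\medskip For $n\ge2$, the single exponent $e-1+\lfloor(n-2)/4\rfloor$
therefore serves in the whole range $p+q>n$. Manivel's theorem requires
about $n$, and Demailly's suggestion about $n/2$. In rank two we can
decide every case.

\bg {\bf Theorem B.} {\em Let $p+q>n$ and $k\ge0$. There exist a smooth
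projective $n$-fold $X$, a nef bundle $E$ of rank two, an ample line
bundle $L$ and an integer $d\ge0$ with
$H^{p,q}(X,S^dE\ot(\det E)^k\ot L)\ne0$ if and only if}
$$k\le\min\Big(n-p,\;n-q,\;\frac{3n-2p-2q}{4}\Big).$$

Take $p+q=n+1$, add a trivial summand to $E$, and compare with
Theorem A. This gives:

\mg {\bf Corollary C.} {\em Let $e\ge2$. For every $(a,b)\ne(0,0)$, the
conclusion of Theorem A fails in general for $l=1$, $m=0$ and
$k=\rho(a,b)$. If $n\ge100e^3+2$, or if $e=2$ and $n\ge2$, the least
$k\ge0$ such that
$$H^{p,q}(X,S^dE\ot(\det E)^k\ot L)=0$$
for all $X,E,L,d$ and all $p+q>n$ is $k=\lfloor(n+2)/4\rfloor$.}

\medskip So in an exponent of the form $l+\rho(a,b)$ or $e-1+\rho(a,b)$,
no value of $\rho$ away from the origin can be decreased. Two questions
remain open. We do not know whether the term $25e^3$ can be removed
from (iii). And for a fixed $l\ge2$, with $m=0$ and $a+b$ large, we only
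locate the best exponent between $1+\rho$ and $l+\rho$.

Besides the spectral sequences of \cite{de1,ma}, the proof uses a
geometric fact. If $E$ is ample, the tautological hyperplane bundle on
$\PP(E)$ becomes almost nef on suitable complete intersections of
dimension $\lceil n/2\rceil$. We derive this from a numerical criterion
for ampleness on complete intersections, Proposition E. The examples
needed for Theorem B are constructed in the last section, starting from
compact quotients of bounded symmetric domains.

\section{Proof of Theorem A}

We assume $e\ge2$, since the case $e=1$ is the Kodaira-Akizuki-Nakano
theorem (KAN for short). Projective bundles parametrize quotients,
pull-backs are usually omitted, and $x_+=\max(x,0)$. We denote by
$\sigma_j(\lambda)$ the sum of the last $j$ entries of
$\lambda=(\lambda_1,\ldots,\lambda_e)$. Pull-back by a finite cover of
smooth varieties is injective on Dolbeault cohomology with values in a
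bundle, thanks to the trace map.

\subsection{The Borel-Le Potier filtration, one factor at a time}

By a {\em block} we mean a bundle $\Gamma_0=S^dE\ot\Wedge^jE$ with
$1\le j\le e$, where $d=0$ or $j=e$. We put
$\Gamma_u=S^{d+u}E\ot\Wedge^{j-u}E$ for $0\le u<j$. The next lemma is
the mechanism of both steps of the induction in \cite{ma}.

\mg {\bf Lemma D.} {\em Let $E,W$ be bundles on a smooth projective
variety $Z$, and let ${\cal H}=H^{p+j-1,q}(\PP(E),\cO(d+j)\ot W)$.
\begin{enumerate}
\item If $H^{p,q}(Z,\Gamma_0\ot W)\ne0$, then either ${\cal H}\ne0$, or
$H^{p+u,q+1}(Z,\Gamma_u\ot W)\ne0$ for some $u\ge1$.
\item If ${\cal H}\ne0$, then $H^{p+u,q}(Z,\Gamma_u\ot W)\ne0$ for some
$u\ge0$.
\end{enumerate}}

\noindent{\em Proof.}\enspace Filter the forms on $\PP(E)$ by their
degree on $Z$. By Bott's formula, $\Omega^{p+j-1}_{\PP(E)}(d+j)$ has no
higher direct images, and its direct image has graded pieces
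$\Omega_Z^{p+u}\ot S_{(d+u+1,1^{j-u-1})}E$, $0\le u<j$. This Schur power
is a summand of $\Gamma_u$. The piece $u=0$ is the top quotient, and it
equals $\Omega^p_Z\ot\Gamma_0$. \qed

Suppose that the group in Theorem A is non-zero, with
$p+q>n+\sum(e-j_i)$. We transform it into a sequence of non-zero groups
$H^{p',q'}(Z,W\ot A)$. Here $Z$ is a relative product of copies of
$\PP(E)$ over $X$, the line bundle $A$ is ample, and $W$ is a product of
symmetric and exterior powers of $E$. Initially $Z=X$ and $A=L$. The $k$
initial factors $\det E$ are called {\em columns}, and a column is
{\em intact} as long as it has not been used.

Choose a block in $W$: either an exterior factor other than an intact
column, or a symmetric factor together with an intact column. By
Lemma D(1), one of two moves is possible.
\begin{itemize}
\item An {\em absorption} deletes the block and replaces $(Z,A,p')$ by
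$(\PP(E),\cO(d+j)\ot A,p'+j-1)$.
\item A {\em step} replaces the block by some $\Gamma_u$, $u\ge1$, and
$(p',q')$ by $(p'+u,q'+1)$. If the block contained a column, we regard
$\Wedge^{j-u}E$ as the same column. If the block was an exterior factor,
$S^uE$ is a new symmetric factor.
\end{itemize}
After $B$ steps and any number of absorptions, the number of intact
columns of $W$ minus the number of its symmetric factors is $k-l-B$, and
\begin{equation}\label{slack}
p'+q'-\dim Z>B+\sum(e-j),
\end{equation}
the sum being over the exterior factors $\Wedge^jE$ of $W$. If
$B\le k-l$, a block can therefore be chosen unless $W$ consists of
intact columns, and that case is excluded by (\ref{slack}) and KAN. Since
absorptions shorten $W$, {\em the process can be continued up to
$B=k-l+1$ steps.}

Call a step {\em simple} if it replaces a symmetric factor $S^dE$ and an
intact column by $S^{d+1}E\ot\Wedge^{e-1}E$. Whenever the number of a
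simple step is a multiple of $e$, we {\em freeze} the resulting column,
that is, we never choose it again. The last assertion remains true.
Indeed, suppose that $W$ consists of intact columns and of $f\le B/e$
frozen ones. By Le Potier's isomorphism \cite{lp}, our group is then a
Dolbeault group of an ample line bundle on the relative product over $Z$
of $f$ copies of $\PP(\Wedge^{e-1}E)$. As $p'+q'>\dim Z+f(e-1)$, this
contradicts KAN.

Now stop after $B\le k-l+1$ steps, of which $B'$ are not simple. Undo the
absorptions in reverse order by Lemma D(2). Let $J$ be the sum of all the
integers $u$ met in the steps and in this undoing. We obtain
\begin{equation}\label{out}
H^{p+J,q+B}(X,S_\mu E\ot L)\ne0,
\end{equation}
where $S_\mu E$ is a summand of a product of symmetric and exterior
powers, among which are the columns
$\Wedge^{e-v_1}E,\ldots,\Wedge^{e-v_k}E$. Let $t$ be the number of
positive $v_i$. Then
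\begin{equation}\label{count}
J\ge B,\qquad J\ge\sum v_i,\qquad t\le B+l,\qquad J\ge t+B',
\end{equation}
\begin{equation}\label{rows}
\sigma_j(\mu)\ge\sum_i(j-v_i)_+ .
\end{equation}
The first two inequalities are clear, and (\ref{rows}) is read on the
weights. A column is first used either in a step on a symmetric factor,
or in the absorption of one. The total number of symmetric factors is $l$
plus the number of steps on exterior factors, whence $t\le B+l$. Finally,
for each of the $t$ columns, subtract one from the integer $u$ that first
shortened it. Every non-simple step still contributes at least one
to $J$, whence $J\ge t+B'$.

For $B=k-l+1$, (\ref{out}) forces $k-l+1\le\min(a,b)$. This proves (i).

\subsection{Ampleness on complete intersections}

The notation of Proposition E is independent of the rest of the paper.
Let $P$ be a smooth subvariety of an abelian variety $\cA$, let $H$ be
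very ample on $P$ with $H-K_P$ ample, and let $h\ge1$. For a variety $Y$
over $P$, let $Y_N\to Y$ be the \'etale cover induced by multiplication
by $N$ on $\cA$; it may be disconnected. Put $V_N=H^0(P_N,H)$, and let
$Y_f\subset Y_N$ be the zero scheme of $f\in V_N^h$.

\mg {\bf Proposition E.} {\em Let $Y$ be a projective variety over $P$,
with an ample line bundle $A$ and a line bundle $M$ which is nef on the
fibers of $Y\to P$. Suppose that
$$M^{\dim W-h}\cdot H^h\cdot W\ge0$$
for every subvariety $W\subset Y$ of dimension at least $h$. Then for
every $t>0$ there is an $N$ such that $M+tA$ is ample on $Y_f$ for
general $f\in V_N^h$.}

\medskip Inequalities of this kind govern the complex Hessian equation,
see Chen, Nie and Xu \cite{cnx}. Our proof is algebraic. It uses the
differentiation argument of Faltings \cite{fa} and
Ein-K\"uchle-Lazarsfeld \cite{ekl}, with twisted vector fields on the
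universal family as in Voisin \cite{vo}. The \'etale covers serve to make
the twist of the vertical fields arbitrarily small.

\proof Ampleness is open in proper families \cite[1.2.17]{la}. So if the
conclusion holds for one $f\in V_N^h$, it holds for general
$f\in V_{N'}^h$ whenever $N$ divides $N'$. We use induction on $\dim Y$,
the case $\dim Y\le h$ being trivial.

We may assume $Y$ smooth. Indeed, the hypotheses pass to a resolution
$\nu:Y'\to Y$. Write $\nu^*A=A'+D'$ with $A'$ an ample and $D'$ an
effective $\mathbb Q$-divisor, and let $\Sigma\subset Y$ be a proper
closed set containing the images of $D'$ and of the exceptional locus.
If $M+tA'$ is ample on $Y'_f$ and $M+tA$ is ample on $\Sigma_f$, then
$M+tA$ is nef on $Y_f$. As $t$ is arbitrary, this suffices.

Let $\cK_N$ be the kernel of $V_N\ot\cO\to H$. The universal zero scheme
$\cY\subset Y_N\times V_N^h$ is the total space of $\cK_N^{\oplus h}$
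over $Y_N$. Its generic fiber $Y_K$, over $K=\CC(V_N^h)$, is smooth of
dimension $d=\dim Y-h$, and we may suppose it non-empty. The group
$G=\cA[N]$ acts freely on $\cY$, and $\cY/G$ is a vector bundle over $Y$.
Every cycle on $\cY/G$ is thus rationally equivalent to the pull-back of
an integral cycle on $Y$. Taking degrees with respect to $A$, we get
$\deg Y_K=|G|\,A^d\cdot H^h\cdot Y$, and
\begin{equation}\label{deg}
\deg(GZ)\ \hbox{is a positive multiple of}\ |G|
\end{equation}
for every subvariety $Z\subset Y_K$, where $GZ$ is the union of its
translates.

Let $t_N$ be the infimum of the $t>0$ for which $M+tA$ is ample on $Y_K$.
Suppose that $t_\infty=\inf_Nt_N>0$. Fix positive rational numbers
$\tau,\delta$ with
$$t_\infty(1-1/d)<\tau-d\delta<\tau<t_\infty .$$
From now on $N$ is sufficiently divisible, and the constants implied in
$O(\cdot)$ do not depend on $N$.

\mg {\em A persistent base component.} The hypothesis, applied to
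complete intersections of multiples of $A$, gives $M^iA^{d-i}\ge0$ on
$Y_K$. Hence $(M+tA)^d\ge t\,(M+tA)^{d-1}A$ for $t>0$. This also holds on
each geometric component of $Y_K$, since they are all conjugate. By Siu's
criterion \cite[2.2.15]{la}, a difference $F_1-F_2$ of nef classes is big
if $F_1^d>d\,F_1^{d-1}F_2$. So $M+tA$ is big for $t>t_N(1-1/d)$, and in
particular for $t\ge\tau-d\delta$.

Since $\tau<t_N$, there is a curve $C\subset Y_K$ with
$(M+\tau A)\cdot C<0$. The stable base loci $\BB(M+(\tau-i\delta)A)$,
$0\le i\le d$, increase with $i$, contain $C$ and are nowhere dense.
In an increasing chain of components of these loci through $C$, two
consecutive terms coincide. We thus find $D=M+\tau'A$, with
$0<\tau'<\tau$, and a subvariety $Z\supset C$ of codimension $c\ge1$
which is a component of $\BB(D)$ and lies in $\BB(D+\delta A)$.

\mg {\em Vector fields.} Let $\Theta$ be very ample on $\cA$, and
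restrict it to $P_N\subset\cA$. Numerically, it is $N^{-2}$ times the
pull-back of a fixed class on $P$. By Kodaira vanishing, $H$ is therefore
$0$-regular on the projective space in which $\Theta$ embeds $P_N$, once
$N$ is large. The kernel of its evaluation map on that space is
$1$-regular, so $\cK_N\ot\Theta$ is globally generated. Thus
$T_{\cY/Y_N}$ is generated by $\Theta$-valued {\em vertical} fields. They
act on the sections of every line bundle coming from $Y_N$.

Let $\cT$ be the bundle of vector fields on $Y$ equipped with lifts to
$M$, $A$ and $H$. Choose $c_1$ such that $\cT\ot A^{c_1}$ is globally
generated and $\cK_1\ot A^{c_1}\ot K_Y^{-1}$ is Nakano positive. This
positivity persists on $Y_N$, so $H^1(Y_N,\cK_1\ot A^{c_1})=0$, and
$$V_N\ot H^0(Y_N,A^{c_1})\longrightarrow H^0(Y_N,H\ot A^{c_1})$$
is onto for all $N$. Given $v\in H^0(Y,\cT\ot A^{c_1})$, lift
$f\mapsto v(f)$ to a linear map $V_N^h\to V_N^h\ot H^0(Y_N,A^{c_1})$. View
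this map as an $A^{c_1}$-valued field along $V_N^h$, and subtract it
from $v$. The difference kills the equations of $\cY$, so it is tangent
to $\cY$, and it acts on the sections of the bundles $M^x\ot A^y$. These
fields and the vertical ones together generate $T_\cY$.

\mg {\em Differentiation.} Let $(R,\mm)$ be the local ring of $Y_K$ along
$Z$. Among our fields choose $\partial_1,\ldots,\partial_c$ inducing a
basis of $(\mm/\mm^2)^*$. We include a vertical field if some vertical
field is not tangent to $Z$, and we put the vertical ones last. The twist
of $\partial_i$ is at most $\epsilon_iA$ in the nef order, where
$\epsilon_i=c_1$, or $\epsilon_i=O(N^{-2})$ for a vertical field.

Let $m$ be sufficiently divisible and let $\bb$ be the base ideal of
$|mD|$. Take $\phi\in H^0(Y_K,mD)$. If $r_i<m\delta/(d\epsilon_i)$ for
all $i$, then $\partial_c^{r_c}\cdots\partial_1^{r_1}\phi$ is a section
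of $m(D+\delta A)$ minus an ample class, so it vanishes on $Z$. After
trivializing the bundles, the ring homomorphism
$$\exp(x_c\partial_c)\cdots\exp(x_1\partial_1)\bmod\mm\;:\;
R\longrightarrow(R/\mm)[[x_1,\ldots,x_c]]$$
identifies the target with the completion of $R$. By the Leibniz rule it
maps $\bb$ into the ideal generated by the
$x_i^{\lceil m\delta/(d\epsilon_i)\rceil}$. The length of $R/\bb R$ is
therefore at least $\prod_i m\delta/(d\epsilon_i)$, and likewise along
the translates of $Z$.

On the other hand, $\bb\ot A^{c_2m}$ is globally generated, with $c_2$
independent of $N$. Cut $Y_K$ successively by $c$ general sections of it,
discarding before each cut the components contained in $\BB(D)$. These
contain no translate of $Z$, so
${\rm length}(R/\bb R)\deg(GZ)\le(c_2m)^c\deg Y_K$. It follows that
\begin{equation}\label{bez}
\deg(GZ)/|G|=O(\epsilon_1\cdots\epsilon_c).
\end{equation}

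\mg {\em Conclusion.} For large $N$, (\ref{deg}) and (\ref{bez}) show
that no $\partial_i$ is vertical. So all vertical fields are tangent to
the closure of $Z$ in $\cY$, which is then the inverse image of a
subvariety of $Y_N$. Hence $GZ=W_K$ for a proper subvariety $W\subset Y$.
Put $w_i=A^{\dim W-i}\cdot H^i\cdot W$. By (\ref{bez}), $w_h=O(1)$. Since
$M\cdot C<0$, the curve $C$ is not contracted over $P$. So the image of
$W$ in $P$ has dimension greater than $h$, and $w_{h+1}\ge1$. The
sequence $w_i$ is log-concave \cite[\S1.6]{la}, whence
$w_0\le w_h^{h+1}=O(1)$.

Thus $W$ belongs to a bounded family independent of $N$. By induction,
each member $W'$ of this family admits a pair $(N',f)$ such that
$M+\tau A$ is ample on $W'_f$. This condition is open in $W'$, so
finitely many pairs suffice. If $N$ is a multiple of the corresponding
integers $N'$, then $M+\tau A$ is ample on $W_K$. This contradicts
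$C\subset W_K$. \qed

Let $0\to T\to E\to\xi\to0$ be the tautological sequence on $\PP(E)$.

\mg {\bf Lemma F.} {\em Let $E$ be ample, and let $M$ be an ample line
bundle on $X$. Let $\cF$ be a bundle on $\PP(E)$ with
$H^{a,b}(\PP(E),\cF)\ne0$, where $a+b<n/2$. Then there is a smooth
projective variety $S$ of dimension $\lceil n/2\rceil$ over $\PP(E)$,
finite over $X$, such that $T\ot M$ is ample on $S$ and
$H^{a,b}(S,\cF)\ne0$.}

\proof Take an abelian variety $\cA$ of dimension $g>2\dim\PP(E)$, and
let $P\subset\PP(E)\times\cA$ be the intersection of $g$ general
sufficiently ample divisors. It is smooth. It is finite over $\PP(E)$,
because containing a given positive-dimensional subvariety imposes
arbitrarily many conditions on such a divisor. It embeds in $\cA$,
because the length two subschemes of the fibers over $\cA$ depend on
$g+2\dim\PP(E)$ parameters and each imposes $2g$ conditions. We have
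$H^{a,b}(P,\cF)\ne0$.

Let $H$ be a very ample power of $\xi$ on $P$, such that $H-K_P$ is ample
and all the bundles $(\Omega^i_P\ot\cF)^*\ot H$ are Nakano positive. Put
$h=\dim P-\lceil n/2\rceil$, and let $S=P_f$ for general $f\in V_N^h$.
Whatever $N$ is, the bundles $\Omega^i_{P_N}\ot\cF\ot H^{-j}$, $j\ge1$,
have no cohomology on $P_N$ below the top degree. By the Koszul complex,
the same holds for their restrictions to $S$, and restriction to $S$ is
injective on $H^b(\Omega^a_{P_N}\ot\cF)$. The resolution of $\Omega^a_S$
by the bundles $\Omega^{a-j}_{P_N}\ot S^j((H^{-1})^{\oplus h})|_S$ now
shows that $H^{a,b}(P_N,\cF)\to H^{a,b}(S,\cF)$ is injective, since
$a+b<\dim S$.

Let $Y=\PP(T)\to P$, with tautological quotient $\eta$. On $Y$, the
bundle $E$ has a nef quotient $E_2$ of rank two, an extension of $\xi$
by $\eta$. So $\xi+\eta$ is nef and relatively ample, and $2\xi+\eta$ is
ample. We have $\dim Y=n+2e-3\le2h$. For a subvariety $W$ of dimension
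$h+j$ we thus have $j\le h$, and
$$\eta^j\cdot\xi^h\cdot W
=c_{h+j}\big(E_2^{\oplus j}\oplus\xi^{\oplus(h-j)}\big)\cdot W\ge0,$$
since Chern classes of nef bundles are non-negative (\cite{bg},
\cite[8.2.1]{la}).

By Proposition E, for any rational $\epsilon>0$ we can choose $N$ so that
the $\mathbb Q$-twisted bundle $T\langle\epsilon\xi\rangle$ is ample on
$S$. Its determinant is $\det E-\xi+(e-1)\epsilon\xi$. For small
$\epsilon$, the class $2\det E-\xi$ is therefore ample on $S$. Hence $S$
is finite over $X$ and $T\langle2\epsilon\det E\rangle$ is ample. We take
$\epsilon$ so small that $M-2\epsilon\det E$ is ample on $X$, and replace
$S$ by a suitable component. \qed

\subsection{Forms on the bundle of frames}

Let $\lambda=(\lambda_1\ge\cdots\ge\lambda_e\ge0)$, and put
$F_\lambda=(S_\lambda E\ot L)^*$. By Serre duality,
$H^{p,q}(X,S_\lambda E\ot L)$ is dual to $H^{a,b}(X,F_\lambda)$. We say
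that $(n,s,\lambda)$ {\em occurs} if this group is non-zero for some
$a+b=s$, some $n$-fold $X$, some nef $E$ of rank $e$ and some ample $L$.

\mg {\bf Lemma G.} {\em Suppose that $(n,s,\lambda)$ occurs, that $s<n$
and that $R=\lambda_e-e+1$ is positive. Then $(n,s-2R-i,\mu)$ occurs for
some $0\le i\le e^2$ and some $\mu$ with
$\sigma_j(\mu)\ge\sigma_j(\lambda)-R-i$ for all $j$.}

\proof Let $U=\CC^e$ and $Z=\PP(E\ot U)$. The complement $Z^0$ of the
divisor $\{\det=0\}$ is a principal $PGL(U)$-bundle over $X$. Its
cotangent bundle is the pull-back of an extension
$$0\longrightarrow\Omega_X\longrightarrow\widetilde\Omega
\longrightarrow\g\longrightarrow0,\qquad\g={\mathfrak{sl}}(E).$$
We claim that
\begin{equation}\label{frame}
H^{b'}(X,\Wedge^{a'}\widetilde\Omega\ot F_\nu)=0
\quad\hbox{if }a'+b'<n\hbox{ and }\nu_e\ge e.
\end{equation}
Put $d=|\nu|$ and $p'=\dim Z-a'$. By Cauchy's formula, the multiplicity
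bundle of $S_\nu U$ in the direct image of $\Omega^{p'}_{Z^0}(d)$ is
$\Wedge^{p'}\widetilde\Omega\ot S_\nu E$. We get the same bundle from
$\Omega^{p'}_Z(d)$. Indeed, it is enough to check this for relative
forms, on a fiber. There the polar parts of order $r\ge1$ lie, as
$GL(U)$-modules, in
$$\big({\rm Sym}(E\ot U)/(\det)\big)\ot\Wedge^\bullet(E\ot U)
\ot(\det U)^{-r}.$$
The highest weights of the first factor have last entry zero, and all
entries of the weights of the second are at most $e$. So every highest
weight of the product has last entry at most $e-r$, and $S_\nu U$ does
not appear. As $\Omega_Z^{p'}(d)$ has no higher direct images, KAN on $Z$
gives $H^{n-b'}(X,\Wedge^{p'}\widetilde\Omega\ot S_\nu E\ot L)=0$. Since
$\det\widetilde\Omega=K_X$, this is dual to (\ref{frame}).

Now consider the truncated Koszul complex
$$0\to\Omega^a_X\to\Wedge^a\widetilde\Omega\to
\Wedge^{a-1}\widetilde\Omega\ot\g\to\cdots\to
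\Wedge^{a-R+1}\widetilde\Omega\ot S^{R-1}\g\to\cR\to0 .$$
It is exact, and $\cR$ is filtered by direct summands of the bundles
$$\Omega_X^{a-R-i}\ot\Wedge^{i+1}\g\ot S^{R-1}\g,\qquad 0\le i\le e^2 .$$
For $v<R$, the components $S_\nu E$ of $S_\lambda E\ot S^v\g$ have
$\nu_e\ge e$. By (\ref{frame}), $H^{a,b}(X,F_\lambda)$ is thus a quotient
of $H^{b-R}(X,\cR\ot F_\lambda)$. So $H^{a-R-i,b-R}(X,F_\mu)\ne0$ for
some component $S_\mu E$ of
$S_\lambda E\ot\Wedge^{i+1}\g\ot S^{R-1}\g$. The weight $\mu-\lambda$ is
a sum of at most $R+i$ roots, and $\mu_e\ge\lambda_e-(R-1)-(e-1)>0$. \qed

\subsection{The induction}

{\bf First step.} We combine Lemmas F and G. Fix a real number
$1\le\gamma<2$ and an integer $c$ such that
\begin{equation}\label{par}
(\gamma-1)e^2\le(2-\gamma)(c-e+1).
\end{equation}
Put $\Phi_0(\lambda)=0$, $\Phi_1(\lambda)=2(\lambda_e-c)_+$, and
$$\Phi_j(\lambda)=(2-\gamma)(\lambda_e-c)_+
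+\gamma(\sigma_j(\lambda)-jc)+j\qquad(2\le j<e).$$

\mg {\bf Lemma H.} {\em If $(n,s,\lambda)$ occurs, then
$s\ge2^{-j}n+\Phi_j(\lambda)$ for some $0\le j<e$.}

\proof We use induction on $e$, the case $e=1$ being KAN. For given $n$,
take a counterexample with $s$ minimal. In particular $s<n$.

Suppose first that $\lambda_e>c$, and apply Lemma G. We have
$\lambda_e-c=R-(c-e+1)\le R$, so $\Phi_1(\lambda)-\Phi_1(\mu)\le2R$. For
$j\ge2$, (\ref{par}) gives
$$\Phi_j(\lambda)-\Phi_j(\mu)\le(2-\gamma)(\lambda_e-c)+\gamma(R+i)
\le2R+i .$$
So $(n,s-2R-i,\mu)$ is a smaller counterexample, which is absurd.

Hence $\lambda_e\le c$, and $s<n/2$. After a finite cover \cite{bg}, we
have $L=M^{2|\lambda|+1}$. Replacing $E$ by $E\ot M$, we may suppose that
$E$ is ample and $L=M^{|\lambda|+1}$. On $\pi:\PP(E)\to X$ consider
$$\cF=(S_{\lambda'}T\ot\xi^{\lambda_e}\ot L)^*,\qquad
\lambda'=(\lambda_1,\ldots,\lambda_{e-1}).$$
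By Bott's theorem, $R\pi_*\cF=F_\lambda$. Moreover each
$R^i\pi_*(\Omega^j_\pi\ot\cF)$ is a sum of bundles $F_\mu$ with
$\mu+\delta=w(\lambda+\delta-\theta)$. Here $w$ is a permutation,
$\delta$ is half the sum of the positive roots, and $\theta$ is a sum of
distinct positive roots. In the dominance order,
$w\lambda\preceq\lambda$ and $w(\delta-\theta)\preceq\delta$, so
$\mu\preceq\lambda$. Every function $\Phi_j$ is thus at least as large at
$\mu$ as at $\lambda$. By minimality, these $F_\mu$ have no Dolbeault
cohomology in total degree less than $s$. It follows that
$H^{b-1}\big((\Omega^a_{\PP(E)}/\pi^*\Omega^a_X)\ot\cF\big)=0$, so that
$H^{a,b}(X,F_\lambda)$ injects into $H^{a,b}(\PP(E),\cF)$.

Let $S$ be given by Lemma F. On $S$, the bundle $\cF^*$ is the product of
$S_{\lambda'}(T\ot M)$ and the ample line bundle
$\xi^{\lambda_e}\ot M^{\lambda_e+1}$. Therefore
$(\lceil n/2\rceil,s,\lambda')$ occurs in rank $e-1$. The pair
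$(e-1,c-1)$ satisfies (\ref{par}); let $\Phi'_j$ be the corresponding
functions. To contradict the induction hypothesis, it remains to check
that $\Phi_{j+1}(\lambda)\le\Phi'_j(\lambda')$. For $j=0$ and $j\ge2$
this is immediate from $\lambda_e\le c$. For $j=1$, put $x=\lambda_e-c$
and $y=\lambda_{e-1}-c$. The inequality reads
$\gamma(x+y)+2\le2(y+1)_+$, and it holds because $x\le\min(0,y)$. \qed

\mg {\bf Second step.} We prove (ii) and (iii). Any $S_\lambda E$ is a
summand of $\bigotimes_{i<e}S^{\lambda_i-\lambda_e}E\ot
(\det E)^{\lambda_e}$, so for (ii) we may assume $l=e-1$ and $m=0$. In
both cases put $r=k-l+1$ and $s=a+b$. In view of (i), we may assume
$\rho(a,b)=\lfloor(s-1)/4\rfloor$. Then $s\le4r$ and $s<n$.

If the group in Theorem A is non-zero, (\ref{out}) shows that
$(n,s-g,\mu)$ occurs, where $g=B+J$. We shall choose $B\le r$, $\gamma$
and $c$ in such a way that
\begin{equation}\label{goal}
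g+\Phi_j(\mu)\ge4r(1-2^{-j})\qquad(1\le j<e).
\end{equation}
This gives $s-g<2^{-j}n+\Phi_j(\mu)$ for all $0\le j<e$, contradicting
Lemma H. Note that if $B=r$, then $g\ge2r$ and (\ref{goal}) holds
for $j=1$.

For (ii), take $B=r$, $\gamma=1$ and $c=e-1$. By (\ref{count}) and
(\ref{rows}), $\sigma_j(\mu)\ge jk-J$. Since $k=r+e-2$, we get for
$j\ge2$
$$g+\Phi_j(\mu)\ge r+j(k-e+2)=(j+1)r\ge4r(1-2^{-j}).$$

For (iii), take $\gamma=3/2$ and $c=e^2+e-1$, and put $C=7c+2$. Then
$r>25e^3>(2e+1)C>12c$. Perform $2eC$ steps. If at least $C$ of them are
not simple, we stop there; then $k-t\ge r-1-2eC\ge C$. Otherwise at least
$C$ columns have been frozen, and we continue up to $B=r$. In both cases,
at least $C$ of the integers $v_i$ are at most $1$.

For $j=1$ only the first case remains to be checked. There $B'\ge C$ and
$\mu_e\ge k-t$, so (\ref{count}) gives
$$g+\Phi_1(\mu)\ge(t-l)+(t+C)+2(k-t-c)\ge2r .$$
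For $j\ge2$, put $\varphi_j(0)=(3j+1)/2$, and
$\varphi_j(v)=v+1+\frac32(j-v)_+$ for $v>0$. From $g\ge t-l+\sum v_i$ and
(\ref{rows}) we obtain
$$g+\Phi_j(\mu)\ge\sum_{i=1}^k\varphi_j(v_i)-l+j-\frac{3j+1}{2}\,c
\ge(j+1)r-1-\frac{3j+1}{2}\,c,$$
because $\varphi_j\ge j+1$. Since $\varphi_2(0)=\varphi_2(1)=7/2$, for
$j=2$ we may add $C/2$ to the right-hand side, which becomes $3r$. For
$j\ge3$, as $r\ge12c$, the right-hand side is at least
$\frac78(j+1)r\ge4r(1-2^{-j})$. This establishes (\ref{goal}) and
completes the proof of Theorem A.

\section{Non-vanishing in rank two}

We now prove Theorem B. Its condition reads $k\le\min(a,b)$ and
$a+b-2k\ge n/2$. It is necessary, by (\ref{out}) with $l=1$ and $B=k$,
and by Lemma H. For the converse we begin with the extremal case.

\mg {\bf Lemma I.} {\em For all $a,b\ge0$ there are a smooth projective
variety $X$ of dimension $2(a+b)$, a nef bundle $E$ of rank two and an
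ample line bundle $L$ with $H^{a,b}(X,(S^{a+b}E\ot L)^*)\ne0$.}

\proof Let first $b=0$. If $a=0$, take a point. Otherwise let $X$ be a
smooth compact quotient of the domain of positive planes in a hermitian
space of signature $(2,a)$, by a torsion-free lattice of $SU(2,a)$. Such
lattices exist by Borel's theorem \cite{bo}. Let $E$ be the tautological
plane subbundle of the flat bundle $V$, and put $F=(V/E)^*$. The form is
negative on $E^\perp$, so the curvature formula for subbundles shows that
$E$ is Griffiths semipositive, hence nef. We have $\Omega_X=E\ot F$ and
$\det F=\det E$. The bundle $L=\det E$ is ample, since $L^{a+2}=K_X$.
Finally, $S^aE\ot L$ is a direct summand of $\Omega^a_X$, as required.

We pass from $b$ to $b+1$. Put $d=a+b$ and $W=E\oplus\cO_X$. Let
$\pi:X'\to X$ be the $\PP^2$-bundle of rank two quotients $Q$ of $W$. The
bundle $Q$ is nef. The map $E\to Q$ degenerates along a relative line
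$D$, and
$$\cO(D)=\det Q\ot(\det E)^{-1},\qquad\Omega_\pi(\log D)=E^*(-D).$$
The exact sequence $0\to S^{d+1}Q^*\to S^{d+1}W^*\to S^dW^*(D)\to0$ shows
that the complex $R\pi_*\big(\Omega^j_\pi(\log D)\ot S^{d+1}Q^*(-D)\big)$
equals
$$S^dW^*[-1],\qquad0,\qquad S^{d+1}W^*[-2]$$
for $j=0,1,2$ respectively. We thus get a map
$$H^{a,b}(X,(S^dW\ot L)^*)\longrightarrow
H^{b+1}\big(X',\Omega^a_{X'}(\log D)(-D)\ot(S^{d+1}Q\ot L)^*\big),$$
whose kernel is a quotient of $H^{a-2,b-2}(X,(S^{d+1}W\ot L)^*)$. This
last group is zero by Lemma H, since $a+b-4<\frac12\dim X$. The source is
non-zero, so the target is non-zero too.

For large $N$, choose a finite cover $f:X''\to X'$ with $f^*D=ND''$,
where $X''$ and $D''$ are smooth \cite[4.1.12]{la}. The line bundle
$L''=L(D'')$ has class $(L-\frac1N\det E)+\frac1N\det Q$, so it is ample.
Pull-back maps $\Omega^a_{X'}(\log D)(-D)$ into
$$f_*\Omega^a_{X''}(-D'')\subset f_*\Omega^a_{X''}(\log D'')(-D''),$$
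and the trace maps the latter sheaf back to
$\Omega^a_{X'}(\log D)(-D)$. So pull-back is split injective, and
$H^{a,b+1}(X'',(S^{d+1}Q\ot L'')^*)\ne0$. \qed

On a curve of genus two, $H^{1,0}(K^{-1})$ and $H^{0,1}(K^{-1})$ are both
non-zero. A product with such a curve therefore increases by one the
dimension and either $a$ or $b$. Suppose that $n/2\le a+b<n$. Start from
Lemma I for a pair $a_1\le a$, $b_1\le b$ with $a_1+b_1=n-a-b$, and take
products with curves. This settles the case $k=0$.

It remains to increase $k$. Suppose that
$H^{p,q}(X,S^dE\ot(\det E)^k\ot L)\ne0$, with $p+q>n+1$. By KAN and
Le Potier's theorem, $d\ge2$. On $\pi:\PP(E)\to X$ we have the exact
sequence
$$0\to\Omega^p_X\ot S^dE\to\pi_*\Omega^p_{\PP(E)}(d)\to
\Omega^{p-1}_X\ot S^{d-2}E\ot\det E\to0 .$$
Twisting by $(\det E)^k\ot L$ and applying KAN on $\PP(E)$, we find that
$$H^{p-1,q-1}(X,S^{d-2}E\ot(\det E)^{k+1}\ot L)\ne0 .$$
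Given $(n,a,b,k)$ satisfying the condition of Theorem B, take an
untwisted example for $(n,a-k,b-k)$ and apply this operation $k$ times.
The result is the required non-zero group.

\end{document}
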